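\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\nb}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\newcommand{\bS}{\mathbb S}

\begin{document}
\title{Existence of global weak solutions to the two-dimensional compressible Navier-Stokes equations with non-decaying data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the isentropic compressible Navier-Stokes equations in the plane have a global weak solution for every adiabatic exponent $\gamma>1$ and all bounded initial data with density bounded away from zero. No smallness, periodicity, or convergence at spatial infinity is assumed. Our class of data also allows vacuum and unbounded functions, and it contains almost every realization of many stationary random fields. For data with uniformly local energy, we show that the local energy grows at most double exponentially in time.
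\end{abstract}

\section{Introduction}

The density $\rho\ge0$ and the velocity $u$ of an isentropic viscous gas satisfy
\begin{equation}\label{NS}
\begin{split}
&\pd_t\rho+\nb\cdot(\rho u)=0,\\
&\pd_t(\rho u)+\nb\cdot(\rho u\otimes u)+\nb p(\rho)=\nb\cdot\bS(u),
\end{split}
\end{equation}
where $p(\rho)=\rho^\gamma$ and $\bS(u)=\mu\nb u+(\lambda+\mu)(\nb\cdot u)I$. We assume $\gamma>1$, $\mu>0$, and $\lambda+\mu\ge0$. We consider \eqref{NS} on $\R^2\times(0,\infty)$, with initial values $\rho_0$ and $m_0$ for $\rho$ and $m=\rho u$. The energy density is
\[
e=\frac{|m|^2}{2\rho}+P(\rho),\qquad P(\rho)=\frac{\rho^\gamma}{\gamma-1}.
\]
Where $\rho=0$, the quotient is $0$ if $m=0$ and $+\infty$ otherwise.

Nash \cite{Nash} and Itaya \cite{Itaya} constructed classical solutions, locally in time, for bounded H\"older data that need not decay. Global weak solutions for large data are due to Lions \cite{Lions}. Feireisl, Novotn\'y, and Petzeltov\'a \cite{F01,FNP,F} extended his theory to a range of exponents which is $\gamma>1$ in two dimensions. This theory rests on the finiteness of the total energy. It applies on a torus, in a bounded domain, and in unbounded domains when the data have finite energy relative to a state prescribed at infinity \cite{Lions,NoSt}. It does not cover, for instance, $\rho_0=1$ with a quasi-periodic velocity. To our knowledge, global existence for general bounded data has been open in every dimension larger than one.

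Much more is known for incompressible fluids. In the plane, bounded or uniformly locally square integrable data give global solutions \cite{GMS,Basson,Zelik}; see \cite{CK} for the Euler equations. In $\R^3$, Bradshaw, Kukavica, and Tsai \cite{BKT} constructed global weak solutions for a class of growing data. They estimate the energy on a family of cubes whose size increases with the distance from the origin. They then pass to coarser and coarser families, for which the time of validity of the estimate tends to infinity. Families with slower growth were used in \cite{BCT}.

The purpose of this paper is to solve the compressible problem in the plane using the idea of \cite{BKT}. We write $\av{g}_B$ for the mean of $g$ over a ball $B$, and $C_w$ for weakly continuous functions of time. Set $r=2\gamma/(\gamma-1)$, so that $r'=2\gamma/(\gamma+1)$. We use the weights and quadratic forms
\[
\phi_{x,R}(y)=\frac1{R^2}\Bigl(1+\frac{|y-x|^2}{R^2}\Bigr)^{-3},
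\qquad
\cQ_\phi(v)=\int\bS(v):\nb(\phi v)\,dy .
\]

\begin{definition}[Weak and local energy solutions]\label{def.sol}
A pair $(\rho,u)$ with $\rho\ge0$ is a weak solution on $\R^2\times[0,T]$ if the following hold for every ball $B$:
\begin{enumerate}
\item $e\in L^\infty(0,T;L^1(B))$ and $u\in L^2(0,T;H^1(B))$;
\item $\rho\in C([0,T];L^1(B))$ and $\rho u\in C_w([0,T];L^{r'}(B))$, with initial values $\rho_0$ and $m_0$;
\item the equations \eqref{NS} hold in the sense of distributions, and so does
\begin{equation}\label{renorm}
\pd_tb(\rho)+\nb\cdot(b(\rho)u)+(\rho b'(\rho)-b(\rho))\nb\cdot u=0
\end{equation}
for every $b\in C^1([0,\infty))$ which is constant near infinity.
\end{enumerate}
It is a local energy solution if, in addition, for every $x$ and all sufficiently large $R$, the weight $\phi=\phi_{x,R}$ satisfies
\begin{equation}\label{LEI}
\int\phi\,e(t)\,dy+\int_0^t\cQ_\phi(u)\,ds\le\int\phi\,e_0\,dy+\int_0^t\!\!\int(e+p)\,u\cdot\nb\phi\,dy\,ds
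\end{equation}
for all $t\in[0,T]$. A solution is global if this holds for every $T<\infty$.
\end{definition}

Our assumption on the data involves only averages over large balls.

\begin{definition}\label{def.data}
The data $(\rho_0,m_0)$, with $\rho_0\ge0$, are admissible if there are $E_0,\rho_*>0$ with the following property. For every $\e>0$ there is $D\ge1$ such that
\[
\av{e_0}_{B(x,R)}\le E_0\quad\text{and}\quad\av{\rho_0}_{B(x,R)}\ge\rho_*
\qquad\text{whenever } R\ge(D+|x|)^\e .
\]
\end{definition}

In particular, the data are admissible if $\rho_0$, $1/\rho_0$, and $m_0$ are bounded. Further examples are given in Section~\ref{sec.data}. Our main result is the following.

\begin{theorem}[Global existence]\label{thm.main}
Let $\gamma>1$, and let $(\rho_0,m_0)$ be admissible. Then \eqref{NS} has a global local energy solution with these data. Moreover, there is $A=A(\gamma,\mu,\lambda,E_0,\rho_*)$ such that, for every $T<\infty$ and $\alpha\in(0,1/2]$, there is $D\ge1$ with
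\[
\sup_{0\le t\le T}\av{e(t)}_{B(x,R)}+\int_0^T\av{|\nb u|^2}_{B(x,R)}\,dt\le A
\qquad\text{whenever } R\ge(D+|x|)^\alpha .
\]
\end{theorem}

We briefly describe the proof. The energy flux has size $e|u|$, and $e$ has no regularity. Since $H^1(\R^2)$ does not embed in $L^\infty$, we can control the mean energy on balls of radius $R$ only for a time of order $1/\log R$. Thus larger balls alone do not give a longer time, as they do in \cite{BKT}. Instead, we double the radius after each such time interval. The sum of the lengths of these intervals diverges, though only like the harmonic series. This leads us to estimate the energy on balls of radius
\[
\ell(x,t)=(D+|x|)^{\e e^{\Lambda t}} .
\]
The estimate holds as long as the exponent stays below $1/2$, that is, up to the time $T_\e=\Lambda^{-1}\log(1/(2\e))$. As in \cite{BKT}, one sequence of approximate solutions satisfies the estimates for all these families of balls, and $T_\e\to\infty$ as $\e\to0$.

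There are two further difficulties. First, the viscous flux is not small in a vacuum region, so we must show that such regions stay much smaller than $\ell$. Second, the usual proof of strong convergence of the density integrates a defect over the whole domain. Here we must show that no defect arrives from infinity, and this again comes down to the harmonic series.

Radii that depend on time, and data whose energy is bounded on average over slowly growing balls, go back to the work of Fritz and Dobrushin \cite{FD} on infinite particle systems. The use of $L^q$ estimates with a large $q$ is due to Yudovich \cite{Y}, and related logarithmic inequalities were applied to \eqref{NS} by Desjardins \cite{Des}.

When the assumptions on the data are uniform in space, so are the bounds on the solution.

\begin{theorem}[Uniformly local data]\label{thm.uloc}
Assume that $\rho_0\ge0$ and, for some $R_*>0$,
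\begin{equation}\label{uloc}
\sup_x\int_{B(x,1)}e_0\,dy<\infty,\qquad\inf_x\int_{B(x,R_*)}\rho_0\,dy>0 .
\end{equation}
Then there is a global local energy solution such that, for some $C$ and all $t\ge0$,
\[
\sup_x\Bigl(\int_{B(x,1)}e(t)\,dy+\int_0^t\!\!\int_{B(x,1)}(|u|^2+|\nb u|^2)\,dy\,ds\Bigr)\le\exp(Ce^{Ct}).
\]
\end{theorem}

We make no claim about uniqueness or about three dimensions. We obtain \eqref{LEI} only for wide weights, because approximate velocities are not known to converge strongly on the vacuum set.

Section~\ref{sec.data} gives examples of admissible data and approximates them by periodic data. Section~\ref{sec.apriori} contains the a priori bounds. Theorem~\ref{thm.main} is proven in Section~\ref{sec.construction}, where we also state the parts of the Lions-Feireisl theory that we use. Theorem~\ref{thm.uloc} is proven in Section~\ref{sec.uloc}.

\section{The space of initial data}\label{sec.data}

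\begin{lemma}\label{lem.examples}
Data satisfying \eqref{uloc} are admissible. So is almost every realization of a stationary random field $(\rho_0,m_0)$ with a finite range of dependence, provided that $\rho_0\geq0$, that $\int_{[0,1]^2}e_0$ has finite moments of all orders, and that $\int_{[0,1]^2}\rho_0$ has positive expectation.
\end{lemma}

\begin{proof}
The first statement follows by covering and packing a large ball with balls of a fixed radius.

For the second, consider a square of side $k$ with vertices in $\Z^2$. The mean of $e_0$ or $\rho_0$ over it is an average of $k^2$ finitely dependent variables with finite moments. The probability that it differs from its expectation by more than half of that expectation is therefore $O(k^{-N})$ for every $N$. By the Borel-Cantelli lemma, almost surely, for every $j$ and all large $k$, this happens for no such square within distance $k^j$ of the origin. A ball $B(x,R)$ with $R\ge(D+|x|)^\e$ lies between two lattice squares of side comparable to $R$, and these are within distance $C(R+R^{1/\e})$ of the origin. The claim follows on taking $D$ large.
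\end{proof}

For example, one may take droplets of gas centered at the points of a Poisson process, separated by vacuum, with independent Gaussian velocities.

As in \cite{FNP}, we fix a large exponent $\beta>\max\{4,\gamma\}$, depending only on $\gamma$. For $\delta\in[0,1]$ we set
\[
p_\delta(\rho)=\rho^\gamma+\delta\rho^\beta,\qquad P_\delta(\rho)=\frac{\rho^\gamma}{\gamma-1}+\frac{\delta\rho^\beta}{\beta-1}.
\]
A \emph{$\delta$-solution} is a weak solution with $p$ and $P$ replaced by $p_\delta$ and $P_\delta$. We make the same replacement in $e$ and in \eqref{LEI}. Note that $p_\delta$ and $P_\delta$ are comparable, uniformly in $\delta$. Periodic functions are always regarded as functions on $\R^2$.

Given a function $d\ge1$ and $\e\in(0,1/2)$, we shall use the condition
\begin{equation}\label{H}
\av{e_0}_{B(x,R)}\le E_1\quad\text{and}\quad\av{\rho_0}_{B(x,R)}\ge\rho_1
\qquad\text{whenever } d(x)^{\e/2}\le R\le d(x)^{1/2}.
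\end{equation}

\begin{lemma}\label{lem.approx}
Let $(\rho_0,m_0)$ be admissible. There are $\delta_n\to0^+$ and smooth $2n\Z^2$-periodic data $(\rho_{0,n},m_{0,n})$, with $\rho_{0,n}>0$, such that:
\begin{enumerate}
\item $(\rho_{0,n},m_{0,n},e_{0,n})\to(\rho_0,m_0,e_0)$ in $L^1_\loc$, where $e_{0,n}$ is computed with $P_{\delta_n}$;
\item for every $\e\in(0,1/2)$, all sufficiently large $D$, and all $n\ge D$, these data satisfy \eqref{H} with $E_1=C(E_0+1)$, $\rho_1=\rho_*/16$, and
\[
d(x)=d_n(x):=D+\operatorname{dist}(x,2n\Z^2).
\]
\end{enumerate}
If \eqref{uloc} holds, then for all large $n$ the two inequalities in \eqref{H} hold, with suitable $E_1$ and $\rho_1$, for all $x$ and all $R$ larger than a fixed constant.
\end{lemma}

\begin{proof}
Restrict the data to $[-n,n)^2$, and denote the periodic extension by a tilde. Let $\zeta_n$ be a standard mollifier supported in $B(0,1/n)$, and set
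\[
\rho_{0,n}=\zeta_n*\tilde\rho_0+\frac1n,\qquad m_{0,n}=\zeta_n*\tilde m_0 .
\]
Choose $\delta_n\le1/n$ so that $\delta_n\rho_{0,n}^\beta\le1/n$. By Jensen's inequality,
\[
\frac{|m_{0,n}|^2}{\rho_{0,n}}\le\zeta_n*\frac{|\tilde m_0|^2}{\tilde\rho_0},\qquad e_{0,n}\le C(1+\zeta_n*\tilde e_0).
\]
The first bound shows that $e_{0,n}\to e_0$ almost everywhere on $\{\rho_0=0\}$, and on $\{\rho_0>0\}$ this is clear. The second bound gives local uniform integrability. This proves (1).

For (2), we may assume $x\in[-n,n]^2$, so that $d_n(x)=D+|x|$. Let $R$ be as in \eqref{H}. The ball $B(x,R+1)$ meets at most four period cells. Each piece, translated back to $[-n,n]^2$, lies in a ball $B(x',R+1)$ with $D+|x'|\le2d_n(x)$. Also, $B(x,R-1)\cap[-n,n]^2$ contains a ball of radius $R/4$. For large $D$ we have $R/4\ge(2d_n(x))^{\e/4}$. Hence Definition~\ref{def.data}, with exponent $\e/4$, applies to all of these balls and gives (2). The last statement follows from the same argument for one fixed radius, followed by covering and packing.
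\end{proof}

\section{A priori bounds}\label{sec.apriori}

In this section, constants may depend on $\gamma,\mu,\lambda,E_1,\rho_1$. They never depend on $\delta$ or on the period. We fix
\[
\theta=\frac1{2r},\qquad\eta=\frac\theta\beta,
\]
and note that $1+\eta<\gamma$.

\begin{definition}\label{def.suitable}
A periodic $\delta$-solution on $[0,T]$ is suitable if $\rho\in C([0,T];L^\gamma_\loc)$, if $\rho^{\beta+1}$ and $e|u|$ are integrable on bounded subsets of $\R^2\times[0,T]$, and if the following implication holds for all $\phi=\phi_{x,R}$ and $t\le T$. Suppose that, for some finite $C_\phi$,
\begin{equation}\label{coercive}
\cQ_\phi(v)\ge-C_\phi\int\phi\,\rho(s)|v|^2\,dy
\end{equation}
for all $s\in[0,t]$ and all $v$ with $\int\phi(|v|^2+|\nb v|^2)<\infty$. Then \eqref{LEI} holds at time $t$.
\end{definition}

Such solutions are constructed in Lemma~\ref{lem.periodic}.

\subsection{Pressure estimate}

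The next lemma is the interior pressure estimate of Lions \cite{Lions}. We include the proof because we need the bound to be polynomial in $K$.

\begin{lemma}\label{lem.pressure}
Let $(\rho,u)$ be a suitable periodic $\delta$-solution, $B$ a ball of radius one, and $I$ a time interval with $|I|\le1$. Assume that, for some $K\ge1$,
\[
\sup_{t\in I}\int_{2B}e\,dy+\int_I\|u\|_{H^1(2B)}^2\,dt\le K .
\]
Then
\[
\int_I\!\int_BP_\delta(\rho)^{1+\eta}\,dy\,dt+\int_I\|e\|_{L^{1+\eta}(B)}\,dt\le CK^3 .
\]
\end{lemma}

\begin{proof}
Let $\psi\in C_0^\infty(2B)$ equal one on $B$, and let $\cA$ denote convolution with $y/(2\pi|y|^2)$. Set $b=(1+\rho)^\theta$ and $\Psi=\psi\cA(\psi b)$. All norms below are taken over $2B$.

We have $\|b\|_{L^{2r}}\le CK$. Since $2r>2$, the Calder\'on-Zygmund inequality gives
\[
\|\cA(\psi b)\|_{L^\infty}+\|\nb\Psi\|_{L^{2r}}\le CK .
\]
By truncation, \eqref{renorm} holds for this $b$. Therefore
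\[
\pd_t\Psi=-\psi\cA\,\nb\cdot(\psi bu)+\psi\cA\bigl(bu\cdot\nb\psi-\psi(\rho b'-b)\nb\cdot u\bigr).
\]
The operator $\cA\,\nb\cdot$ is bounded on $L^r$, and $\cA$ maps $L^a$ to $L^{2r}$ when $1/a=1/2+1/(2r)$. Since $|\rho b'-b|\le b$, we get $\|\pd_t\Psi\|_{L^r}\le CK\|u\|_{H^1}$. Also,
\[
\|\rho u\|_{L^{r'}}\le\|\rho\|_{L^\gamma}^{1/2}\|\sqrt\rho\,u\|_{L^2}\le CK .
\]
These bounds and $\rho\in L^{\beta+1}_\loc$ allow us to use $\Psi$, after mollification, as a test function in the momentum equation. We obtain
\begin{align*}
\int_I\!\int\psi^2p_\delta\,b
={}&\Bigl[\int\rho u\cdot\Psi\Bigr]_{\pd I}-\int_I\!\int\rho u\cdot\pd_t\Psi\\
&-\int_I\!\int(\rho u\otimes u-\bS(u)):\nb\Psi-\int_I\!\int p_\delta\nb\psi\cdot\cA(\psi b).
\end{align*}
For the convective term we use $\|\rho u\|_{L^{r'}}\|u\|_{L^{2r}}\|\nb\Psi\|_{L^{2r}}\le CK^2\|u\|_{H^1}$. Every term on the right is then bounded by $CK^3$.

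Finally, $P_\delta^{1+\eta}\le Cp_\delta b$ by the choice of $\eta$, and $\|\rho|u|^2\|_{L^{1+\eta}}\le C\|\rho\|_{L^\gamma}\|u\|_{H^1}^2$.
\end{proof}

\subsection{Flux estimate}

\begin{lemma}\label{lem.sob}
Let $B$ be a ball of radius $R$, and let $g\ge0$ and $q\ge2(1+\eta)/\eta$. Set $\vartheta=(1+\eta)/(\eta q)$ and $G=\av{g^{1+\eta}}_B^{1/(1+\eta)}$. Then
\begin{align}
\av{g\,|v-\av v_B|}_B&\le C\sqrt q\,\av g_B^{1-\vartheta}G^\vartheta\,\av{R^2|\nb v|^2}_B^{1/2},\label{sob1}\\
\av{g\,|v|}_B&\le C\sqrt q\,\av g_B^{1-\vartheta}G^\vartheta\,\av{R^2|\nb v|^2+|v|^2}_B^{1/2}.\label{sob2}
\end{align}
\end{lemma}

\begin{proof}
In two dimensions, $\av{|v-\av v_B|^q}_B^{1/q}\le C\sqrt q\,\|\nb v\|_{L^2(B)}$; see \cite[Lemmas 7.12 and 7.16]{GT}. By interpolation, $\av{g^{q'}}_B^{1/q'}\le\av g_B^{1-\vartheta}G^\vartheta$. H\"older's inequality gives \eqref{sob1}, and \eqref{sob2} follows because $\av g_B\le G$.
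\end{proof}

\begin{lemma}\label{lem.flux}
Let $(\rho,u)$ be a suitable periodic $\delta$-solution, and let $B$ be a ball of radius $R\ge R_1$, where $R_1$ depends only on $\gamma$. Let $1/R\le\tau\le1$ and $|I|\le\tau$. If $A\ge1$ and
\[
\sup_{t\in I}\av{e}_{2B}+\int_I\av{|\nb u|^2+(2R)^{-2}|u|^2}_{2B}\,dt\le A,
\]
then
\[
\int_I\av{e|u|}_B\,dt\le C_A\,R\,(\tau\log R)^{1/2}.
\]
\end{lemma}

\begin{proof}
Cover $B$ by $O(R^2)$ unit balls, and apply Lemma~\ref{lem.pressure} on each of them with $K=CAR^4$. This shows that $G(t)=\av{e(t)^{1+\eta}}_B^{1/(1+\eta)}$ satisfies $\int_IG\,dt\le C_AR^{14}$.

Now take $q=\log R$. Then $2\vartheta\le1$ and $R^\vartheta\le C$, so that
\[
\int_IG^{2\vartheta}\,dt\le\tau^{1-2\vartheta}(C_AR^{14})^{2\vartheta}\le C_A\tau .
\]
By \eqref{sob2} and the Cauchy-Schwarz inequality in time,
\[
\int_I\av{e|u|}_B\,dt\le C_A\sqrt q\,\Bigl(\int_IG^{2\vartheta}\,dt\Bigr)^{1/2}\Bigl(\int_I\av{R^2|\nb u|^2+|u|^2}_B\,dt\Bigr)^{1/2}.
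\]
The last factor is at most $C_AR$, and the proof is complete.
\end{proof}

\subsection{Main estimate}

We first record an averaging formula. Let $\ell>0$ be Lipschitz with constant at most $1/4$. Let $\omega>0$ vary by a bounded factor on each ball $B(y,\ell(y))$. Then, for $g\ge0$,
\begin{equation}\label{average}
\int\omega g\,dy\sim\int\omega(y)\av g_{B(y,\ell(y))}\,dy .
\end{equation}
This follows from Fubini's theorem, since the set $\{y:|y-z|<\ell(y)\}$ lies between $B(z,4\ell(z)/5)$ and $B(z,4\ell(z)/3)$.

Suppose that $R\ge\ell(x)$, and set $\phi=\phi_{x,R}$ and $h(y)=R+|y-x|$. Then $\ell(y)\le R+|y-x|/4$. Hence $h$, $\ell$, and $\phi\sim R^4h^{-6}$ all vary by bounded factors on each ball $B(y,\ell(y))$. Moreover,
\begin{equation}\label{weights}
\ell\le h,\qquad|\nb\phi|\le C\phi/h,\qquad\int\phi\,dy=\pi/2 .
\end{equation}

The next lemma controls the viscous flux, provided that there is some mass on a scale smaller than $\ell$.

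\begin{lemma}\label{lem.coercive}
Let $\ell\ge R_0$ be Lipschitz with constant at most $1/4$, where $R_0$ is sufficiently large. Assume that $\rho\ge0$ satisfies
\begin{equation}\label{thick}
\av\rho_{B(y,\ell(y)^{3/4})}\ge\frac{\rho_1}8,\qquad\av{\rho^\gamma}_{B(y,\ell(y)^{3/4})}\le\ell(y)^2\qquad\text{for all } y .
\end{equation}
Then, for $R\ge\ell(x)$, $\phi=\phi_{x,R}$, and $v$ as in Definition~\ref{def.suitable},
\[
\cQ_\phi(v)\ge c\int\phi\Bigl(|\nb v|^2+\frac{|v|^2}{h^2}\Bigr)dy-\frac C{R^2}\int\phi\rho|v|^2\,dy .
\]
\end{lemma}

\begin{proof}
Fix $y$, write $\ell=\ell(y)$, and take means over $B(y,\ell^{3/4})$. We apply \eqref{sob1} with $g=\rho$ and $q=\log\ell$. By \eqref{thick}, $(G/\av\rho)^\vartheta\le(8\ell^2/\rho_1)^\vartheta\le C$. Hence
\[
\av\rho\,|\av v|\le\av{\rho|v|}+\av{\rho|v-\av v|}
\le\av\rho^{1/2}\av{\rho|v|^2}^{1/2}+C\av\rho\bigl(\ell^{3/2}\log\ell\,\av{|\nb v|^2}\bigr)^{1/2}.
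\]
Dividing by $\av\rho\ge\rho_1/8$ and using the Poincar\'e inequality, we get
\[
\av{|v|^2}\le C\av{\rho|v|^2}+C\ell^{7/4}\av{|\nb v|^2}.
\]
Multiply by $\phi h^{-2}$, integrate in $y$, and use \eqref{average} with the radius $\ell^{3/4}$. Since $\ell^{7/4}h^{-2}\le R_0^{-1/4}$,
\[
\int\phi\frac{|v|^2}{h^2}\le\frac C{R^2}\int\phi\rho|v|^2+CR_0^{-1/4}\int\phi|\nb v|^2 .
\]
On the other hand, \eqref{weights} and Young's inequality give
\[
\cQ_\phi(v)\ge\frac\mu2\int\phi|\nb v|^2-C\int\phi\frac{|v|^2}{h^2}.
\]
The lemma follows when $R_0$ is large.
\end{proof}

We can now state the a priori bound and its time of validity.

\begin{theorem}\label{thm.apriori}
There are constants $A,\Lambda,R_0\ge1$, depending only on $\gamma,\mu,\lambda,E_1,\rho_1$, with the following property. Let $\e\in(0,1/2)$ and
\[
T\le T_\e:=\frac1\Lambda\log\frac1{2\e}.
\]
Let $(\rho,u)$ be a suitable periodic $\delta$-solution on $[0,T]$. Let $d$ be a $1$-Lipschitz function with the same periods, such that $d^\e\ge R_0$ and \eqref{H} holds. Set
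\[
\ell(x,t)=d(x)^{\e e^{\Lambda t}}.
\]
Then, for all $t\le T$, all $x$, and all $R\ge\ell(x,t)$, we have, with $B=B(x,R)$,
\begin{equation}\label{apriori}
\sup_{s\le t}\av{e(s)}_B+\int_0^t\Bigl\langle|\nb u|^2+\frac{|u|^2}{R^2}+\frac{e|u|}R\Bigr\rangle_B\,ds\le A .
\end{equation}
Furthermore, \eqref{LEI} holds on $[0,t]$ with $\phi=\phi_{x,R}$, and $\rho(t)$ satisfies \eqref{thick} with $\ell=\ell(\cdot,t)$.
\end{theorem}

\begin{proof}
We choose $A$ first, then $\Lambda$, and then $R_0$. For $t\le T$ we have $R_0\le\ell\le d^{1/2}$, and $\ell(\cdot,t)$ is Lipschitz with constant at most $1/4$. Also,
\begin{equation}\label{ell}
\pd_t\log\ell=\Lambda\log\ell,\qquad t\le e^{\Lambda t}\le\log\ell .
\end{equation}

Let $t_*$ be the largest time in $[0,T]$ such that, for all $t\le t_*$, the density $\rho(t)$ satisfies \eqref{thick} with $\ell(\cdot,t)$, and
\begin{equation}\label{boot}
\int_0^t\av{e|u|}_{B(y,\ell(y,t))}\,ds\le\ell(y,t)\qquad\text{for all } y .
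\end{equation}
The quantities in \eqref{thick} and \eqref{boot} are continuous in $(y,t)$ and periodic in $y$. By \eqref{H}, all three inequalities are strict at $t=0$. It is therefore enough to prove the conclusions for $t\le t_*$, and to show that the three inequalities remain strict for such $t$.

\smallskip
\emph{Step 1. The energy.} Let $t\le t_*$ and $R\ge\ell(x,t)$. Since $\ell$ increases in time, Lemma~\ref{lem.coercive} applies to $\phi=\phi_{x,R}$ at every time $s\le t$. Thus \eqref{coercive} holds, and we may use \eqref{LEI} on $[0,t]$.

We apply \eqref{average} with the radius $\ell(\cdot,t)$. By \eqref{H}, \eqref{boot}, and \eqref{weights},
\begin{equation}\label{inflow}
\int\phi\,e_0\le CE_1,\qquad\int_0^t\!\!\int\frac\phi h\,e|u|\le C\int\frac{\phi(y)}{h(y)}\,\ell(y,t)\,dy\le C .
\end{equation}
Since $p_\delta\le Ce$, it follows that, for $s\le t$,
\[
\int\phi\,e(s)+c\int_0^s\!\!\int\phi\Bigl(|\nb u|^2+\frac{|u|^2}{h^2}\Bigr)\le C(E_1+1)+\frac C{R^2}\int_0^s\!\!\int\phi\,e .
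\]
We have $t\le R^2$ by \eqref{ell}, so Gr\"onwall's inequality bounds the left side by a constant. On $B$ we have $\phi\ge R^{-2}/8$ and $h\le2R$. Together with \eqref{inflow}, this gives \eqref{apriori}, with a constant $A$ that does not depend on $\Lambda$ or $R_0$.

\smallskip
\emph{Step 2. The density.} Fix $y$, and write $\ell=\ell(y,t)$ and $a=\ell^{3/4}$. Test the continuity equation with a cutoff which equals one on $B(y,a/2)$ and is supported in $B(y,a)$. Using \eqref{H}, the inequality $\rho|u|\le C(1+e)$, and \eqref{apriori} on $B(y,\ell)$, we obtain
\[
\av{\rho(t)}_{B(y,a)}\ge\frac{\rho_1}4-\frac{CA\,t\,\ell^2}{a^3}\ge\frac{\rho_1}4-CA\,\ell^{-1/4}\log\ell .
\]
Also, $\av{\rho(t)^\gamma}_{B(y,a)}\le CA\ell^{1/2}$. Hence both inequalities in \eqref{thick} are strict if $R_0$ is large.

\smallskip
\emph{Step 3. The flux.} Fix $y$, and set $\ell_j=2^{-j}\ell(y,t)$. Let $J$ be the largest index with $\ell_J\ge\ell(y,0)$. Define $s_j$ by $\ell(y,s_j)=\ell_j$ for $0\le j\le J$, and put $s_{J+1}=0$. The intervals $I_j=[s_{j+1},s_j]$ cover $[0,t]$. On $I_j$ we have $\ell_j/2\le\ell(y,\cdot)\le\ell_j$. Thus \eqref{ell} gives
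\[
|I_j|\le\frac{\log2}{\Lambda\log(\ell_j/2)}\le\tau_j:=\frac1{\Lambda\log\ell_j}.
\]
If $R_0$ is large in terms of $\Lambda$, then $1/\ell_j\le\tau_j\le1$.

Cover $B(y,\ell_0)$ by $O(4^j)$ balls $B(y',\ell_j)$ with $|y'-y|\le\ell_0$. Since $\ell_0\le d(y)^{1/2}$, we have $d(y')\le2d(y)$, and so $\ell(y',s_j)\le2\ell_j$. Therefore \eqref{apriori}, at the time $s_j$, applies to each ball $B(y',2\ell_j)$. By Lemma~\ref{lem.flux},
\[
\int_{I_j}\av{e|u|}_{B(y,\ell_0)}\,ds\le C_A\,\ell_j\,(\tau_j\log\ell_j)^{1/2}=C_A\Lambda^{-1/2}\ell_j .
\]
Summing over $j$, we see that the left side of \eqref{boot} is at most $2C_A\Lambda^{-1/2}\ell(y,t)$. We choose $\Lambda$ so that $2C_A\Lambda^{-1/2}\le1/2$. Then \eqref{boot} is strict as well, and $t_*=T$.
\end{proof}

\section{Construction of global solutions}\label{sec.construction}

We use the following convergence, required on every ball $B$:
\begin{equation}\label{conv}
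\begin{gathered}
\rho_n\to\rho\ \text{ in } C_w([0,T];L^\gamma(B)),\qquad\rho_nu_n\to\rho u\ \text{ in } C_w([0,T];L^{r'}(B)),\\
u_n\rightharpoonup u\ \text{ in } L^2(0,T;H^1(B)).
\end{gathered}
\end{equation}
It will be accompanied by the bounds
\begin{equation}\label{bounds}
\sup_n\Bigl(\sup_{t\le T}\int_Be_n\,dy+\int_0^T\!\!\int_BP_{\delta_n}(\rho_n)^{1+\eta}\,dy\,dt\Bigr)<\infty .
\end{equation}

Our first lemma passes to the limit in \eqref{LEI} without strong convergence of $u_n$.

\begin{lemma}\label{lem.closure}
Let either $\delta_n=\delta$ for all $n$, or $\delta_n\to\delta=0$. Assume \eqref{conv} and \eqref{bounds}, that $\rho_n\to\rho$ in $L^1_\loc(\R^2\times[0,T])$, and that
\begin{equation}\label{tails}
\int_0^T\!\!\int_{B(0,M)}\bigl(|\nb u_n|^2+(1+\rho)|u_n|^2+e_n|u_n|\bigr)\,dy\,dt\le CM^4\qquad\text{for } M\ge1 .
\end{equation}
Let $\phi=\phi_{x,R}$ and $t\le T$ be such that $\rho$ satisfies \eqref{coercive} and $\int\phi\,e_n(0)\to\int\phi\,e(0)$. If $(\rho_n,u_n)$ satisfies \eqref{LEI} at time $t$ up to an error which tends to zero, then $(\rho,u)$ satisfies \eqref{LEI} at time $t$.
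\end{lemma}

\begin{proof}
Since $\phi$ and $\nb\phi$ are $O(|y|^{-6})$, the bound \eqref{tails} reduces each convergence of a space-time integral below to a local one. Let $\chi\ge0$ belong to $C_0^\infty(\R^2)$.

The space $L^{r'}(B)$ embeds compactly in $H^{-1}(B)$, because $r'>1$. Likewise, $L^\gamma(B)$ embeds compactly in $W^{-1,a}(B)$ for some $a>2$, and $\chi|u_n|^2$ is bounded in $L^1(0,T;W^{1,a'})$. Therefore \eqref{conv} gives
\[
\iint\chi\rho_n|u_n|^2\to\iint\chi\rho|u|^2,\qquad\iint\chi(\rho_n-\rho)|u_n|^2\to0 .
\]
Since $\sqrt{\rho_n}\,u_n\rightharpoonup\sqrt\rho\,u$ in $L^2_\loc$, the first limit shows that this convergence is strong. The two limits together show that $w_n=u_n-u$ satisfies
\begin{equation}\label{wn}
\int_0^T\!\!\int\phi\rho|w_n|^2\to0 .
\end{equation}

By \eqref{bounds} and the convergence of $\rho_n$, it follows that $e_n\to e$ and $p_{\delta_n}(\rho_n)\to p_\delta(\rho)$ in $L^1_\loc$. Both sequences are bounded in $L^\infty_tL^1_y\cap L^1_tL^{1+\eta}_y$ on every ball. By interpolation, they converge strongly in $L^2_tL^a_y$ for some $a>1$. Since $u_n\rightharpoonup u$ in $L^2_tL^{a'}_y$, the last term of \eqref{LEI} converges. The first term is lower semicontinuous, because $e$ is a convex function of $(\rho,m)$.

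Finally, by weak convergence,
\[
\int_0^t\cQ_\phi(u_n)\,ds=\int_0^t\cQ_\phi(u)\,ds+\int_0^t\cQ_\phi(w_n)\,ds+o(1).
\]
The second integral on the right has a non-negative lower limit, by \eqref{coercive} and \eqref{wn}.
\end{proof}

Next we construct suitable periodic solutions. We add a higher order viscosity to the scheme of \cite{FNP}, a device used for incompressible flows in \cite{BdV}.

\begin{lemma}\label{lem.periodic}
Let $\delta>0$ and $T<\infty$. For all smooth periodic data with positive density, there is a suitable periodic $\delta$-solution on $[0,T]$.
\end{lemma}

\begin{proof}
In this proof, norms are taken over the torus, and constants may depend on the data, $\delta$, $T$, and $\phi$. For $\nu,\kappa\in(0,1]$, consider
\begin{equation}\label{reg}
\begin{split}
&\pd_t\rho+\nb\cdot(\rho u)=\nu\Delta\rho,\\
&\pd_t(\rho u)+\nb\cdot(\rho u\otimes u)+\nb p_\delta(\rho)+\nu(\nb\rho\cdot\nb)u=\nb\cdot\bS(u)+\kappa\Delta^3u .
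\end{split}
\end{equation}
For $\kappa=0$, this is the system treated in \cite[Sections 2 and 3]{FNP}. See \cite[Chapter 7]{F} for a version that includes two dimensions; periodicity only removes the boundary conditions.

\smallskip
\emph{Strong solutions.} As in those references, we solve the first equation exactly and project the second onto trigonometric polynomials. These Galerkin solutions conserve mass and satisfy
\[
\frac d{dt}\int e+\int\bS(u):\nb u+\kappa\int|\nb\Delta u|^2+\nu\int P_\delta''(\rho)|\nb\rho|^2=0 .
\]
Since the mass is positive, this bounds $u$ in $L^2_tH^1$ and $\kappa^{1/2}u$ in $L^2_tH^3$, uniformly in $\nu$ and $\kappa$.

Now fix $\nu$ and $\kappa$. Then $u$ is bounded in $L^2_tW^{1,\infty}$, so the maximum principle bounds $\rho$ above and below by positive constants. Testing the first equation with $\Delta\rho$ bounds $\rho$ in $L^\infty_tH^1\cap L^2_tH^2$. Next, test the second equation with $\pd_tu$. The terms
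\[
\rho u\cdot\nb u,\qquad\nu u\Delta\rho,\qquad\nu(\nb\rho\cdot\nb)u,\qquad\nb p_\delta(\rho)
\]
are bounded in $L^2$ by $f(t)(1+\|u\|_{H^3})$, with $f$ bounded in $L^2(0,T)$. Gr\"onwall's inequality then bounds $u$ in $L^\infty_tH^3$ and $\pd_tu$ in $L^2_tL^2$. In the limit we obtain a strong solution of \eqref{reg}, with $u\in L^2_tH^6$.

Multiply the second equation by $\phi u$ and the first by $\phi P_\delta'(\rho)$, and integrate over $\R^2$. After dropping the non-negative terms $\kappa\phi|\nb\Delta u|^2$ and $\nu\phi P_\delta''|\nb\rho|^2$, we get \eqref{LEI} with an additional term on the right. That term is at most
\[
\nu\Bigl|\int_0^t\!\!\int\Bigl(P_\delta(\rho)\Delta\phi+\frac12|u|^2\nb\rho\cdot\nb\phi\Bigr)\Bigr|+C\kappa\int_0^t\|u\|_{H^2}\|u\|_{H^3}\,ds\le C(\nu+\kappa^{1/4}).
\]
Here we moved the derivative from $\rho$ onto $|u|^2\nb\phi$ and used the bound on $\rho$ in $L^\infty_tL^4$. We also used $\|u\|_{H^2}^2\le C\|u\|_{H^1}\|u\|_{H^3}$.

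\smallskip
\emph{The limits.} First let $\kappa\to0$ with $\nu$ fixed. The term $\kappa\Delta^3u$ tends to zero in $L^2_tH^{-3}$. The other terms are handled exactly as in the Galerkin limit of \cite[Section 2]{FNP}, which uses only the equations and the energy bounds. Thus a subsequence converges, in the sense of \eqref{conv}, to a finite energy solution $(\rho_\nu,u_\nu)$ of \eqref{reg} with $\kappa=0$. The densities converge strongly in $L^{\beta+1}$, since $\rho^{\beta/2}$ is bounded in $L^\infty_tL^2\cap L^2_tH^1\subset L^4_{t,y}$.

By \cite[Section 3]{FNP}, the densities $\rho_\nu$ are bounded in $L^{\beta+1}_{t,y}$. Moreover, along a sequence $\nu_n\to0$, the solutions converge to a $\delta$-solution $(\rho,u)$, in the sense of \eqref{conv} and with $\rho_{\nu_n}\to\rho$ in $L^1_{t,y}$.

The weak topologies in \eqref{conv} are metrizable on bounded sets. We may therefore choose $\kappa_n\to0$ so that the strong solutions with parameters $(\nu_n,\kappa_n)$ converge to $(\rho,u)$ in the same sense, with densities bounded in $L^{\beta+1}_{t,y}$. They satisfy \eqref{bounds}. By periodicity and the interpolation used in Lemma~\ref{lem.closure}, they also satisfy \eqref{tails}, and $e|u|$ is locally integrable. Lemma~\ref{lem.closure} now gives the implication in Definition~\ref{def.suitable}. Lastly, $\rho\in C_tL^1\cap L^\infty_tL^\beta\subset C_tL^\gamma$.
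\end{proof}

We recall the local part of the compactness theory of Lions and Feireisl. Let $\cT_k(z)=k\cT(z/k)$, where $\cT$ is smooth and concave, with $\cT(z)=z$ for $z\le1$ and $\cT(z)=2$ for $z\ge3$. A bar denotes a weak limit.

\begin{lemma}[{\cite{F01}, \cite[Section 4]{FNP}, \cite[Chapter 6]{F}}]\label{lem.LF}
Let $\gamma>1$ and $\delta_n\to0$. Let $(\rho_n,u_n)$ be $\delta_n$-solutions on $\R^2\times[0,T]$. Assume that, on every ball $B$, the bounds \eqref{bounds} hold and $u_n$ is bounded in $L^2(0,T;H^1(B))$. Then, along a subsequence, \eqref{conv} holds, $\rho_nu_n\otimes u_n\to\rho u\otimes u$ in distributions, and:
\begin{enumerate}
\item $\overline{\cT_k(\rho)\nb\cdot u}\ge\overline{\cT_k(\rho)}\,\nb\cdot u$ almost everywhere, for every $k$;
\item $\sup_k\limsup_n\|\cT_k(\rho_n)-\cT_k(\rho)\|_{L^{\gamma+1}(B\times(0,T))}<\infty$ for every ball $B$;
\item $(\rho,u)$ satisfies the continuity equation and \eqref{renorm}, and $\rho\in C([0,T];L^1_\loc)$.
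\end{enumerate}
\end{lemma}

Item (1) comes from the effective viscous flux identity, and (2) is the bound on the oscillation defect measure. These are interior statements, proven with compactly supported test functions. The usual deduction of strong convergence from them is not local, and we replace it in Step 2 below.

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Let $(\rho_n,u_n)$ be a suitable periodic $\delta_n$-solution on $[0,n]$ with the data from Lemma~\ref{lem.approx}.

\smallskip
\emph{Step 1. Uniform bounds.} Given $T>0$ and $\alpha\in(0,1/2]$, set $\e=\alpha e^{-\Lambda T}$. Then $T\le T_\e$. Take $D$ as in Lemma~\ref{lem.approx}, with $D^\e\ge R_0$. For large $n$, Theorem~\ref{thm.apriori} applies with $d=d_n$. Since $d_n(x)\le D+|x|$, the solution $(\rho_n,u_n)$ satisfies \eqref{apriori} and \eqref{LEI} on $[0,T]$ whenever $R\ge(D+|x|)^\alpha$. Lemma~\ref{lem.pressure} then gives \eqref{bounds}.

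The sequence does not depend on $T$ or $\alpha$. By a diagonal argument, one subsequence satisfies the conclusions of Lemma~\ref{lem.LF} for all $T$. By lower semicontinuity, the limit $(\rho,u)$ satisfies
\begin{equation}\label{limitbound}
\sup_{t\le T}\av{e(t)}_{B(x,R)}+\int_0^T\av{|\nb u|^2+R^{-2}|u|^2}_{B(x,R)}\,dt\le A\qquad\text{for } R\ge(D+|x|)^\alpha .
\end{equation}
This is the bound in the theorem. From now on we fix $T$ and take $\alpha=1/2$.

\smallskip
\emph{Step 2. Strong convergence of the density.} Set
\[
\sigma=\overline{\rho\log\rho}-\rho\log\rho\ge0,\qquad L_k(z)=z\int_1^z\frac{\cT_k(\xi)}{\xi^2}\,d\xi,\qquad\sigma_k=\overline{L_k(\rho)}-L_k(\rho).
\]
We have $zL_k'-L_k=\cT_k$. By the usual approximation, \eqref{renorm} holds with $b=L_k$, both for $\rho_n$ and for $\rho$. Pass to the limit in the first of these equations and subtract the second. Since the initial densities converge strongly, $\sigma_k(0)=0$. By Lemma~\ref{lem.LF}(1), for every non-negative $\chi\in C_0^\infty(\R^2)$,
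\[
\int\chi\sigma_k(t)\le\int_0^t\!\!\int\sigma_ku\cdot\nb\chi+\int_0^t\!\!\int\chi\bigl(\cT_k(\rho)-\overline{\cT_k(\rho)}\bigr)\nb\cdot u .
\]
As $k\to\infty$, the difference $\cT_k(\rho)-\overline{\cT_k(\rho)}$ tends to zero in $L^1_\loc$. It is bounded in $L^{\gamma+1}_\loc$ by Lemma~\ref{lem.LF}(2), so it tends to zero in $L^2_\loc$. Also, $\sigma_k\to\sigma$ in $L^\infty_tL^{1+\eta}_\loc$, because $1+\eta<\gamma$. Hence, for almost every $t$,
\begin{equation}\label{defect}
\int\chi\sigma(t)\le\int_0^t\!\!\int\sigma u\cdot\nb\chi .
\end{equation}

Write $R_x=(D+|x|)^{1/2}$ and $B_x=B(x,R_x)$, and define
\[
\Phi(t)=\sup_x\frac1{R_x}\int_0^t\av{\sigma|u|}_{B_x}\,ds .
\]
The energy bounds for $\rho_n$ give $\av{\sigma^{1+\eta}}_{B_x}\le C$, uniformly in $x$ and $t\le T$. Thus \eqref{sob2} and \eqref{limitbound} imply, for every interval $I\subset[0,T]$ and every large $q$,
\begin{equation}\label{defectflux}
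\frac1{R_x}\int_I\av{\sigma|u|}_{B_x}\,ds\le C(q|I|)^{1/2}\Bigl(\operatorname*{ess\,sup}_{s\in I}\av{\sigma(s)}_{B_x}\Bigr)^{1-\vartheta},\qquad\vartheta=\frac{1+\eta}{\eta q}.
\end{equation}
With a fixed $q$, this shows that $\Phi$ is finite and continuous. It is also non-decreasing, and $\Phi(0)=0$.

In \eqref{defect}, take a cutoff $\chi$ which equals one on $B_x$ and is supported in $2B_x$. The ball $2B_x$ is covered by a bounded number of balls $B_y$ with $R_y\sim R_x$. We obtain
\begin{equation}\label{sigmaPhi}
\av{\sigma(t)}_{B_x}\le C\Phi(t).
\end{equation}

Suppose that $\Phi(T)>0$. For large $j$, let $t_j$ be the first time at which $\Phi=2^{-j}$. Apply \eqref{defectflux} with $I=[t_{j+1},t_j]$ and $q=j$. Using \eqref{sigmaPhi} and $2^{j\vartheta}\le C$, we find
\[
2^{-j-1}=\Phi(t_j)-\Phi(t_{j+1})\le C\bigl(j\,(t_j-t_{j+1})\bigr)^{1/2}\,2^{-j}.
\]
Thus $t_j-t_{j+1}\ge c/j$ for all large $j$. This is impossible, since these differences sum to at most $T$.

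Therefore $\Phi=0$, and $\sigma=0$ by \eqref{sigmaPhi}. Since $z\log z$ is strictly convex, $\rho_n\to\rho$ in $L^1_\loc(\R^2\times[0,T])$. By \eqref{bounds}, $p_{\delta_n}(\rho_n)\to\rho^\gamma$ in the same space. Hence $(\rho,u)$ is a weak solution of \eqref{NS} with data $(\rho_0,m_0)$.

\smallskip
\emph{Step 3. The energy inequality.} We have $d_n(y)=D+|y|$ on $[-n,n]^2$. So, by \eqref{conv}, the limit $\rho(t)$ satisfies \eqref{thick} with $\ell(y,t)=(D+|y|)^{\e e^{\Lambda t}}$ for every $t\le T$. Lemma~\ref{lem.coercive} then gives \eqref{coercive} for $\phi=\phi_{x,R}$ whenever $R\ge R_x$.

The bound \eqref{tails} follows from \eqref{apriori} on $B=B(0,M)$ with $M\ge D^{1/2}$. For the term containing $\rho$, we use \eqref{limitbound} and
\[
\av{\rho|u_n|^2}_B\le C\av{\rho^\gamma}_B^{1/\gamma}\av{M^2|\nb u_n|^2+|u_n|^2}_B .
\]
Finally, $\int\phi\,e_{0,n}\to\int\phi\,e_0$, by Lemma~\ref{lem.approx}(1) and \eqref{apriori} at $t=0$. Lemma~\ref{lem.closure} now yields \eqref{LEI}, and the proof is complete.
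\end{proof}

\section{Uniformly local data}\label{sec.uloc}

\begin{proof}[Proof of Theorem~\ref{thm.uloc}]
By Lemma~\ref{lem.examples}, the data are admissible. Let $(\rho,u)$ be the solution constructed in Section~\ref{sec.construction}, and let $(\rho_n,u_n)$ be its approximations. By the last statement of Lemma~\ref{lem.approx}, for large $n$ the data of $(\rho_n,u_n)$ satisfy both inequalities in \eqref{H} for all $x$ and all $R\ge R_2$, where $R_2$ is a fixed constant.

Let $A,\Lambda,R_0$ be the corresponding constants from Theorem~\ref{thm.apriori}. Increase $R_0$ so that $R_0\ge R_2^2$. Given $t\geq0$, choose $\e\in(0,1/2)$ with $T_\e\ge t$, and apply that theorem with the constant function $d=R_0^{1/\e}$. We obtain \eqref{apriori} for $(\rho_n,u_n)$ at every point $x$, with
\[
R=R_0^{\,e^{\Lambda t}} .
\]
Letting $n\to\infty$, we conclude that
\[
\sup_x\Bigl(\int_{B(x,1)}e(t)\,dy+\int_0^t\!\!\int_{B(x,1)}(|u|^2+|\nb u|^2)\,dy\,ds\Bigr)\le\pi A\,R_0^{\,4e^{\Lambda t}} .
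\]
This is the asserted bound.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Basson} A.~Basson, \emph{Solutions spatialement homog\`enes adapt\'ees des \'equations de Navier-Stokes}, Thesis, Universit\'e d'\'Evry, 2006.
\bibitem{BdV} H.~Beir\~ao da Veiga, On the suitable weak solutions to the Navier-Stokes equations in the whole space, J. Math. Pures Appl. 64 (1985).
\bibitem{BCT} Z.~Bradshaw, M.~Chernobai, and T.-P.~Tsai, Global Navier-Stokes flows in intermediate spaces, J. Differential Equations (2025).
\bibitem{BKT} Z.~Bradshaw, I.~Kukavica, and T.-P.~Tsai, Existence of global weak solutions to the Navier-Stokes equations in weighted spaces, Indiana Univ. Math. J. 71 (2022); arXiv:1910.06929.
\bibitem{CK} D.~Cobb and H.~Koch, Unbounded Yudovich solutions of the Euler equations, arXiv:2410.05054.
\bibitem{Des} B.~Desjardins, Regularity of weak solutions of the compressible isentropic Navier-Stokes equations, Comm. Partial Differential Equations 22 (1997).
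\bibitem{F01} E.~Feireisl, On compactness of solutions to the compressible isentropic Navier-Stokes equations when the density is not square integrable, Comment. Math. Univ. Carolin. 42 (2001).
\bibitem{F} E.~Feireisl, \emph{Dynamics of Viscous Compressible Fluids}, Oxford University Press, 2004.
\bibitem{FNP} E.~Feireisl, A.~Novotn\'y, and H.~Petzeltov\'a, On the existence of globally defined weak solutions to the Navier-Stokes equations, J. Math. Fluid Mech. 3 (2001).
\bibitem{FD} J.~Fritz and R.~L.~Dobrushin, Non-equilibrium dynamics of two-dimensional infinite particle systems with a singular interaction, Comm. Math. Phys. 57 (1977).
\bibitem{GMS} Y.~Giga, S.~Matsui, and O.~Sawada, Global existence of two-dimensional Navier-Stokes flow with nondecaying initial velocity, J. Math. Fluid Mech. 3 (2001).
\bibitem{GT} D.~Gilbarg and N.~S.~Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.
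\bibitem{Itaya} N.~Itaya, On the Cauchy problem for the system of fundamental equations describing the movement of compressible viscous fluid, K\=odai Math. Sem. Rep. 23 (1971).
\bibitem{Lions} P.-L.~Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol.~2: Compressible Models}, Oxford University Press, 1998.
\bibitem{Nash} J.~Nash, Le probl\`eme de Cauchy pour les \'equations diff\'erentielles d'un fluide g\'en\'eral, Bull. Soc. Math. France 90 (1962).
\bibitem{NoSt} A.~Novotn\'y and I.~Stra\v skraba, \emph{Introduction to the Mathematical Theory of Compressible Flow}, Oxford University Press, 2004.
\bibitem{Y} V.~I.~Yudovich, Non-stationary flows of an ideal incompressible fluid, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963).
\bibitem{Zelik} S.~Zelik, Infinite energy solutions for damped Navier-Stokes equations in $\R^2$, J. Math. Fluid Mech. 15 (2013).
\end{thebibliography}

\end{document}
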